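\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Superlinear Improvements of the Gilbert-Varshamov Bound for Linear and Non-Linear Codes}
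\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At a fixed relative distance, the largest known binary codes of length $n$ exceed the \emph{Gilbert-Varshamov} (GV) bound by a factor of $\Theta(n)$. This factor was obtained for non-linear codes in 2004 and for linear codes of arbitrary rate in 2026. We improve both results by a power of $n$. Fix a prime power $q$, a relative distance $0<\delta<1-1/q$ and $\eps>0$. For every sufficiently large $n$, we show that some $q$-ary linear code exceeds the GV bound by a factor of $n^{1+\theta_q-\eps}$, where $\theta_q=\frac{\log_2q}{3(q-1)}$. For binary linear codes the factor is $n^{4/3-\eps}$. Without linearity, we obtain the factor $n^{2-\eps}$ for every $q$.

Our codes are invariant under a group of coordinate permutations that has both large order and many orbits. The order reduces the number of constraints, the orbits supply a large space of invariant cosets, and the two gains multiply. The main technical ingredients are a stability theorem for the number of low-weight codewords in an invariant code and a sieve based on Gowers uniformity norms.
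\end{abstract}

\section{Introduction}

Write $A_q(n,d)$ for the largest size of a $q$-ary code with length $n$ and minimum distance at least $d$, and $\Vol_q(n,d)=\sum_{i\le d}\binom ni(q-1)^i$ for the size of a Hamming ball. Gilbert and Varshamov~\cite{Gil,Var} proved that $A_q(n,d)\ge q^n/\Vol_q(n,d-1)$, and that linear codes achieve this bound. Algebraic-geometric codes are exponentially larger for certain large alphabets and relative distances~\cite{TVZ}. For binary codes of fixed relative distance no exponential improvement is known, and progress is measured by the factor by which a code exceeds the \emph{Gilbert-Varshamov} (GV) bound.

For non-linear binary codes, Jiang and Vardy~\cite{JV} gained a factor of $\Theta(n)$ by finding large independent sets in locally sparse graphs. Vu and Wu~\cite{VW} proved the $q$-ary version. To our knowledge, this order of growth has not been improved since.

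For linear codes, Gaborit and Z\'emor~\cite{GZ} gained a factor of $\Theta(n)$ in the binary case, at rate $1/2$ and for special lengths. They observed that the low-weight codewords of a double circulant code come in orbits of size $\Theta(n)$. At arbitrary rates, a factor of $\Theta(\sqrt n)$ was obtained in~\cite{HHLT,YZa}. Yuan and Zhu~\cite{YZb} then reached $\Theta(n)$ for all $q$ and $\delta$, and also for quantum codes. They showed that the $O(n)$ low-weight directions of a random code are linearly independent, so that one more parity check removes them. Saglam~\cite{Sag} obtained the same factor for binary codes over a wider range of distances. Most recently, Yuan and Zhu~\cite{YZc} used orbit counting to construct binary linear codes with this factor in subexponential time.

All of these arguments stop at order $n$. In the analogous problem of lattice sphere packing, Klartag~\cite{Kla} gained a factor of order $n^2$, and symmetry gives a further $\log\log n$~\cite{AGZ,GGS}. His proof deforms an ellipsoid continuously and has no evident counterpart in Hamming space. We show, by a different method, that the factor $n$ can be exceeded polynomially for codes as well.

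\subsection{Our Contributions and Techniques}

Let $d-1=\lfloor\delta n\rfloor$. Our first result (Theorem~\ref{thm:linear}) is that, for all large $n$, a $q$-ary linear code of length $n$, dimension $k$ and distance at least $d$ exists whenever
\[
q^k\le n^{1+\theta_q-\eps}\,\frac{q^n}{\Vol_q(n,d-1)},\qquad \theta_q=\frac{\log_2q}{3(q-1)}.
\]
This replaces the factor $c_{q,\delta}\,n$ in~\cite[Theorem~3.1]{YZb} by a higher power of $n$, under the same hypotheses. Our second result (Theorem~\ref{thm:general}) is that
\[
A_q(n,d)\ge n^{2-\eps}\,\frac{q^n}{\Vol_q(n,d-1)}.
\]

Both results come from one construction. Suppose that a group $\Gamma$ of order $g$ permutes the coordinates with about $h$ orbits, and let $\cC$ be a random $\Gamma$-invariant linear code. If $\bx$ is constant on the orbits, then the coset $\cC+\bx$ is also invariant. Its low-weight vectors come in groups of $g$, which gains a factor of $g$ as in~\cite{GZ}. There are about $q^h$ such cosets. If those containing a low-weight vector form a pseudorandom set, then a greedy choice of cosets gains a further factor of about $h$. For a free action we have $gh=n$, and nothing new results. We use an action of $\Gamma=(\Z/m\Z)^s$ in which most coordinates lie in free orbits, while $O(n/\log^2n)$ coordinates lie in many different orbits of size $m$. Then $g$ and $h$ can both be $n^{1-\eps}$.

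The difficulty is that a codeword generating a proper submodule may vanish on most of the short orbits. The usual entropy bound for such codewords~\cite{BM,FL,RS} leaves no room for this loss, because it is tight for repetition codes. We prove that it is nearly tight \emph{only} near repetition codes. We then gain room for the repetition codes themselves by slightly lowering the dimension of certain components of $\cC$. For cyclic $3$-groups, Yuan and Zhu~\cite{YZc} already lower the dimensions of components in this way and prove an entropy saving. We also use their device for reaching every length. A similar rebalancing for lattices appears in~\cite{GGS}.

To obtain a linear code, the chosen cosets must form a subspace. We show that the number of low-weight orbits in a coset is uniform in a Gowers norm of order $\Theta(\log n)$. This lets us divide the subspace into polynomially many cells and treat them as if they were independent. Inside one cell the bad points are linearly independent with high probability, which is the phenomenon used in~\cite{YZb,Sag} and, for lattices, in~\cite{Sch}.

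There are $q^{\Theta(n^2)}$ linear codes of a given positive rate, so a Poisson heuristic suggests that a factor of order $n^2$ should be attainable by linear codes too. We do not prove this; see Remark~\ref{rmk:limit}. Our results do not change the asymptotic rate, and we do not treat quantum codes.

\subsection{Organization}

Section~\ref{sec:prelim} collects notation and standard tools. Section~\ref{sec:stab} proves the stability theorem, and Section~\ref{sec:code} constructs and analyzes the random code. Sections~\ref{sec:linear} and~\ref{sec:general} deduce the bounds for linear and non-linear codes.

\section{Preliminaries}\label{sec:prelim}

We fix a prime power $q$ and $0<\delta<1-1/q$, put $d-1=\lfloor\delta n\rfloor$, and assume that $n$ is large. Logarithms are natural unless a base is shown, and $\dim$ means dimension over $\F_q$. Implied constants depend only on fixed parameters. The function $\dist(D,E)=\dim D+\dim E-2\dim(D\cap E)$ is a metric on the subspaces of a vector space.

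\subsection{Hamming balls}

Let $B\subseteq\F_q^n$ be the set of vectors of weight at most $\delta n$, and let $p=|B|/q^n$. With $H_q$ the $q$-ary entropy function, put $R(x)=1-H_q(x)$ and $R=R(\delta)$. Stirling's formula gives $p=\Theta(n^{-1/2}q^{-Rn})$. Let $\beta_x$ be the distribution on $\F_q$ with mass $1-x$ at zero and $x/(q-1)$ at each other element. Define
\[
\tau=\frac{q\delta}{q-1},\qquad z=\frac{\delta}{(q-1)(1-\delta)},\qquad \bar z=\frac{1+(q-1)z}{q}.
\]
All three numbers lie in $(0,1)$. Since entropy is at most cross-entropy,
\begin{equation}\label{eq:tangent}
q^{-R(x)}\le z^{-x}\bar z,\qquad\text{with equality at }x=\delta .
\end{equation}

\begin{lemma}\label{lem:ball}
Let $n/2\le n'\le n$, let $\bc$ be uniform in $\F_q^{n'}$, and let $w$ be real.
\begin{enumerate}
\item[(a)] $\Pr[\wt(\bc)\le w]=O(n^{-1/2}z^{-w}\bar z^{n'})$.
\item[(b)] Fix $\nu>0$ and a nontrivial additive character $\mathsf e$ of $\F_q$. If $\by$ has distance at least $\nu n'$ from both the zero vector and the all-one vector, then
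\[
\bigl|\E[1_{\wt(\bc)\le w}\,\mathsf e(\by\cdot\bc)]\bigr|\le\exp(-\Omega(n))\,z^{-w}\bar z^{n'}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), sum the identity $\Pr[\wt(\bc)=i]=z^{-i}\bar z^{n'}\Pr[\mathrm{Bin}(n',\delta)=i]$ over $i\le w$. For (b), let $i=\wt(\by)$. The expectation is the coefficient of $\zeta^{\lfloor w\rfloor}$ in
\[
q^{-n'}(1+(q-1)\zeta)^{n'-i}(1-\zeta)^{i}/(1-\zeta).
\]
Apply Cauchy's estimate on $|\zeta|=z$, where $|1+(q-1)\zeta|$ and $|1-\zeta|$ are at most $q\bar z$. If $q>2$, the exponential saving comes from $|1-\zeta|\le1+z<q\bar z$. If $q=2$, it comes from $|1+\zeta||1-\zeta|\le1+z^2<(2\bar z)^2$ and $\min(i,n'-i)\ge\nu n'$.
\end{proof}

\subsection{Group algebras}

Let $r$ be the least prime not dividing $q(q-1)$. Let $\Gamma$ be an abelian $r$-group of order $g$ with character group $\widehat\Gamma$, and identify $\cA=\F_q[\Gamma]$ with $\F_q^g$. The algebra $\cA$ is a product of fields, one for each orbit of $\chi\mapsto\chi^q$ on $\widehat\Gamma$. The degree of each field is the size of its orbit. An $\cA$-module $U$ is therefore a direct sum of vector spaces over these fields. The \emph{multiplicity} $\kappa_U(\chi)$ is the dimension of the summand belonging to $\chi$ over its field. Thus $\dim U=\sum_\chi\kappa_U(\chi)$, and submodules $D,E$ of one module satisfy $\sum_\chi|\kappa_D(\chi)-\kappa_E(\chi)|\le\dist(D,E)$.

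\begin{defn}[Type]
Over each field of $\cA$, write a tuple $(\bu_1,\ldots,\bu_t)\in U^t$ as a matrix with $t$ rows. The direct sum of the column spaces is a submodule of $\cA^t$, called the \emph{type} of the tuple. The tuples whose type is contained in a submodule $D$ form a subspace $D[U]$ of dimension $\sum_\chi\kappa_D(\chi)\kappa_U(\chi)$.
\end{defn}

\begin{lemma}\label{lem:types}
Let $D\subseteq\cA^t$ be a submodule.
\begin{enumerate}
\item[(a)] A uniformly random homomorphism $U\to M$ maps a tuple of type $D$ to a uniform element of $D[M]$.
\item[(b)] Let $U_2$ be a direct summand of $U$ with all multiplicities at least $\kappa$. The $U_2$-component of a tuple of type $D$ has some type $D_2\subseteq D$. The number of tuples with given $D$ and $D_2$ is at most $|D[U]|\,q^{-\kappa\dim(D/D_2)}$.
\item[(c)] At most $(4gq^t)^e$ submodules of $\cA^t$ have distance $e$ from $D$.
\end{enumerate}
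\end{lemma}

\begin{proof}
Parts (a) and (b) are linear algebra over each field. For (c), pass from $D$ down to the intersection and then up, one simple module at a time. A step of dimension $e'$ can be made in at most $2gq^{te'}$ ways, and $e$ has at most $2^e$ compositions.
\end{proof}

\subsection{Two standard inequalities}

The rank of a set of vectors is self-bounding: deleting one vector lowers it by at most one, and the sum of these decrements is at most the rank. The inequality of Boucheron, Lugosi and Massart for self-bounding functions gives the following.

\begin{lemma}[\cite{BLM}]\label{lem:blm}
Keep the columns of a matrix independently, with arbitrary probabilities, and let $\rho$ be the rank of the columns kept. Then $\E[(1-x)^\rho]\le\exp(-x\,\E\rho)$ for $0\le x<1$.
\end{lemma}

For a real function $f$ on a finite abelian group, the Gowers norm~\cite{Gow} is defined by
\[
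\|f\|_{U^\sigma}^{2^\sigma}=\E_{\bx,\by_1,\ldots,\by_\sigma}\prod_{S\subseteq[\sigma]}f\Bigl(\bx+\sum_{i\in S}\by_i\Bigr).
\]
The $2^\sigma$ arguments of $f$ are uniform and pairwise independent. Applying the Cauchy-Schwarz inequality $\sigma$ times gives the following well-known bound.

\begin{lemma}\label{lem:box}
If each $g_i(\by_1,\ldots,\by_\sigma)$ takes values in $[-1,1]$ and does not depend on $\by_i$, then
$\bigl|\E_{\by_1,\ldots,\by_\sigma}f(\bx+\by_1+\cdots+\by_\sigma)\prod_{i=1}^\sigma g_i\bigr|\le\|f\|_{U^\sigma}$ for every $\bx$.
\end{lemma}

\section{Low-Weight Codewords in Invariant Codes}\label{sec:stab}

In this section $tg\le n$, and $D\subseteq\cA^t$ is a submodule, viewed as a code with $t$ blocks of $g$ coordinates. Let $k_i(D)$ be the dimension of the projection to block $i$ of the subcode that vanishes on blocks $1,\ldots,i-1$. These numbers are monotone in $D$ and sum to $\dim D$. Comparing with $D\cap E$ gives $\sum_i|k_i(D)-k_i(E)|\le\dist(D,E)$.

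A \emph{repetition module} is the span of a $\Gamma$-invariant set of lines (one-dimensional subspaces) with pairwise disjoint supports. The set may be empty. Let $\partial(D)$ be the distance from $D$ to the nearest repetition module.

Let $\ell\ge1$ and $0<\delta_1,\ldots,\delta_t<1-1/q$. A uniform element of $D[\cA^\ell]$ is a $t\times\ell$ matrix whose columns are independent and uniform in $D$. Let $\Pi$ be the probability that, for every $i$, row $i$ has weight at most $\delta_i\ell g$.

\begin{thm}\label{thm:stab}
There are $c_0,\eps_0>0$, depending only on $q$ and $\delta$, such that if $|\delta_i-\delta|\le\eps_0$ for all $i$, then
\[
\log_q\Pi\le-\ell\Bigl(\sum_{i=1}^tk_i(D)R(\delta_i)+\frac{c_0\,\partial(D)}{\log n}\Bigr).
\]
\end{thm}

Choose uniformly one of the matrices counted by $\Pi$, and let $X\in D$ be a uniformly chosen column of it. By $\Gamma$-invariance, each coordinate of $X$ in block $i$ is nonzero with probability at most $\delta_i$. Fix an information set $I$ of $D$ with $k_i(D)$ coordinates in block $i$. Let $\beta$ be the product distribution on $\F_q^I$ with factors $\beta_{\delta_i}$ in block $i$. Let $\Delta\ge0$ be the relative entropy of the law of $X_I$ with respect to $\beta$. The first lemma is the usual entropy bound, with its deficit retained.

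\begin{lemma}\label{lem:entropy}
For all $\delta_i\in(0,1-1/q)$, we have $\Pi\le q^{-\ell\sum_ik_i(D)R(\delta_i)}\exp(-\ell\Delta)$.
\end{lemma}

\begin{proof}
Subadditivity and concavity of entropy give $\log(\Pi|D|^\ell)\le\ell H(X)$. Since zero is the most likely value under $\beta_{\delta_i}$,
\[
H(X)+\Delta=-\E\log\beta(X_I)\le\sum_ik_i(D)H_q(\delta_i)\log q.\qedhere
\]
\end{proof}

The next lemma shows that a small deficit forces repeated coordinates. Its first step is in the spirit of Chang's lemma~\cite{Cha}, and its second is a matroid sampling argument of the kind used in~\cite{Kar}. Put $c_1=\tau(1-\tau)/3$ and $\eps_0=c_1/8$.

\begin{lemma}\label{lem:lines}
If $|\delta_i-\delta|\le\eps_0$ for all $i$, then there is a set $\cP$ of lines with pairwise disjoint supports such that $\dist(D,\spn\,\cP)=O(\Delta\log n)$.
\end{lemma}

\begin{proof}
Each of the $tg$ coordinates of $D$ is a linear form $\xi\in\F_q^I$ in the information coordinates. We sample $\beta$ in two stages. First form $S\subseteq I$ by including each coordinate in block $i$ independently with probability $q\delta_i/(q-1)$, which is within $2\eps_0$ of $\tau$. Then put uniform symbols on $S$ and zeros elsewhere.

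\medskip\noindent\textbf{Step 1: a small space of forms.}
Choose a maximal sequence of coordinate forms $\xi_1,\ldots,\xi_b$ such that, for each $i$,
\[
\Pr_S\bigl[\xi_i|_S\notin\spn(\xi_1|_S,\ldots,\xi_{i-1}|_S)\bigr]\ge\tau+c_1 .
\]
They are linearly independent. Let $W$ be their span. We claim that $b=O(\Delta)$.

Let $Z$ be the function on $\F_q^I$ that counts the nonzero values among $\xi_1,\ldots,\xi_b$. Then $\E Z(X_I)\le(\delta+\eps_0)b$. The rank $\rho$ of $\xi_1|_S,\ldots,\xi_b|_S$ has mean at least $(\tau+c_1)b$. Under $\beta$ and given $S$, some $\rho$ of the forms take independent uniform values. For $\lambda>0$, Lemma~\ref{lem:blm} with $x=(1-1/q)(1-\exp(-\lambda))$ gives
\[
\log\E_\beta\exp(-\lambda Z)\le-(1-\exp(-\lambda))(\delta+c_1/2)\,b.
\]
By the variational inequality for relative entropy,
\[
\Delta\ge-\lambda\,\E Z(X_I)-\log\E_\beta\exp(-\lambda Z)\ge\bigl[(1-\exp(-\lambda))(\delta+c_1/2)-\lambda(\delta+\eps_0)\bigr]b.
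\]
The bracket is positive for a small constant $\lambda$, which proves the claim.

\medskip\noindent\textbf{Step 2: a small exceptional set.}
Regard each $\iota\in I$ as a linear functional on $W$. Let $N=\lceil2\log_2n\rceil$, and let $S_0\subseteq I$ contain each element independently with probability $\tau_0=\tau^2/(2N)$. Define
\[
J=\{\iota\in I:\Pr[\iota\notin\spn\,S_0]>1/2\}.
\]
At most $b$ elements of $S_0$ lie outside the span of the other elements. Taking expectations gives $\tau_0|J|/2\le b$, so $|J|=O(\Delta\log n)$.

Call a subset of $I$ \emph{rigid} if every form in $W$ that vanishes on it is supported in $J$. Let $S'$ be an independent copy of $S$. Then $S\cap S'$ can be coupled to contain $N$ independent copies of $S_0$. Hence, except with probability $n2^{-N}\le1/n$, it spans every $\iota\notin J$ and is therefore rigid.

\medskip\noindent\textbf{Step 3: repeated coordinates.}
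Let $\xi$ be any coordinate form. Call $S$ \emph{matching} if $\xi|_S=w|_S$ for some $w\in W$. By maximality, this has probability greater than $1-\tau-c_1=(1-\tau)^2+2c_1$. By Step~2 we can fix a matching set $S'$, with witness $w'$, such that $S\cap S'$ is rigid with probability at least $1-c_1$ over $S$.

If $S$ is matching with witness $w$ and $S\cap S'$ is rigid, then $w-w'$ is supported in $J$. So $\xi-w'$ vanishes on $S\setminus J$ with probability greater than $(1-\tau)^2+c_1\ge(1-\tau+2\eps_0)^2$. It follows that $\xi-w'$ has at most one nonzero entry outside $J$.

Let $D'\subseteq D$ be the subspace on which all forms in $W$ and all coordinates in $J$ vanish. It has codimension $O(\Delta\log n)$. On $D'$, every coordinate is a fixed multiple of a single information coordinate. Thus $D'$ lies in the span of at most $|I|=\dim D$ lines with disjoint supports, and the lemma follows.
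\end{proof}

\begin{lemma}\label{lem:symmetrize}
If $\cP$ is a set of lines with pairwise disjoint supports, then $\partial(D)\le13\,\dist(D,\spn\,\cP)$.
\end{lemma}

\begin{proof}
Let $E=\spn\,\cP$ and $e=\dist(D,E)$. Since $D$ is invariant, $\dist(E,\gamma E)\le2e$ for all $\gamma\in\Gamma$. Form the bipartite graph between $\cP$ and $\gamma\cP$ that joins two lines when their supports meet. Each component contributes at most one dimension to $E\cap\gamma E$, so a component with $v$ vertices contributes $v$ or $v-2$ to $\dist(E,\gamma E)$. This is at least $v/3$ unless the component consists of two copies of the same line. Hence $|\cP\triangle\gamma\cP|\le6e$.

Let $\cP^*$ consist of the lines that lie in $\gamma\cP$ for more than half of all $\gamma$. This set is invariant. Any two of its lines lie in a common $\gamma\cP$, so their supports are disjoint. Finally, $|\cP\triangle\cP^*|\le2\,\E_\gamma|\cP\triangle\gamma\cP|\le12e$.
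\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Lemmas~\ref{lem:lines} and~\ref{lem:symmetrize} give $\partial(D)=O(\Delta\log n)$. Substitute this into Lemma~\ref{lem:entropy}.
\end{proof}

\section{A Random Code with Many Invariant Cosets}\label{sec:code}

The goal of this section is the following theorem. In it, $N_\bv(\bx)$ counts orbits of low-weight vectors in a coset, and $\overline N$ is its approximate mean.

\begin{thm}\label{thm:code}
Fix an integer $s\ge2$ and $0<\alpha<1$. For all large $n$ there are integers $\ell=\Theta(n^\alpha)$ and $h\ge n^{1-1/s}$ with the following property. Let $k,j,\sigma$ be positive integers with
\[
1\le q^kp\le n^2,\qquad 2\log_qn\le j\le R\ell/10,\qquad 2^\sigma\le\ell/\log^2n.
\]
Then there are spaces $U_0,V$ of dimensions $k-j$ and $j$, a linear map $G:U_0\oplus V\to\F_q^n$, a subspace $\cF\subseteq\F_q^n$, a number $\mu=O(q^kp\,n^{\alpha-1})$, and functions $\overline N:\cF\to[0,\mu q^{-j}]$ and $N_\bv:\cF\to\Z_{\ge0}$ for $\bv\in V$, such that:
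\begin{enumerate}
\item[(i)] $\wt(\bu G)\ge d$ for every nonzero $\bu\in U_0$;
\item[(ii)] if $\bv\ne\mathbf0$ and $N_\bv(\bx)=0$, then $\wt((\bu+\bv)G+\bx)\ge d$ for every $\bu\in U_0$;
\item[(iii)] $\|N_\bv-\overline N\|_{U^\sigma}\le\exp\bigl(-h/(2^{\sigma+1}\log^2n)\bigr)$ for every $\bv\in V$.
\end{enumerate}
\end{thm}

\subsection{The construction}

\textbf{The coordinates.} Let $m$ be the largest power of $r$ with $m^s\le n^{1-\alpha}$, and let $Q$ be the least power of $r$ with $Q\ge\log^2n$. Take $\Gamma=(\Z/m\Z)^s$, so that $g=m^s=\Theta(n^{1-\alpha})$. For each $a\in\{0,\ldots,m/Q-1\}^{s-1}$, let $\gamma\in\Gamma$ act on $\Z/m\Z$ by adding $(1,a)\cdot\gamma$. Take $\lfloor n/(g\log^2n)\rfloor$ copies of each of these \emph{short orbits}. Their total number is
\[
h=\Theta\bigl(n/(m\log^{2s}n)\bigr)\ge n^{1-1/s}.
\]
Write $n-hm=\ell g+n_0$ with $0\le n_0<g$, and add $\ell$ \emph{regular orbits}, which are copies of $\Gamma$. Expanding $n_0$ in base $r$, fill the last $n_0$ coordinates with $O(\log n)$ orbits that are quotients of $\Gamma$. Let $Y$ be the set of coordinates outside the regular orbits. Then $\F_q^n=\cA^\ell\oplus\F_q^Y$, and we call the two components of a vector its \emph{regular part} and its \emph{$Y$-part}. We have
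\[
\ell=\Theta(n^\alpha),\qquad |Y|=O(n/\log^2n),\qquad h=o(n),\qquad h/\ell\ge n^{\Omega(1)}.
\]

Let $\cF$ be the $h$-dimensional space of vectors that are constant on each short orbit and zero elsewhere. Split each short orbit into \emph{packets}, the cosets of the subgroup of order $Q$ in $\Z/m\Z$. Let $M_Y\subseteq\F_q^Y$ be the submodule of vectors with sum zero on every packet, and put $M=\cA^\ell\oplus M_Y$.

The short orbit indexed by $a$ contributes to $M_Y$ the characters $i\cdot(1,a)$ with $i\in\Z/m\Z$ and $Q\nmid i$. For such $i$, the congruence $ia\equiv ia'\pmod m$ forces $a\equiv a'\pmod{m/Q}$. So different $a$ give different characters, and
\begin{equation}\label{eq:multY}
\kappa_{M_Y}(\chi)=O(\ell/\log^2n)\qquad\text{for every }\chi.
\end{equation}

\textbf{The messages.} Let $\Phi\le\widehat\Gamma$ be the subgroup of $r$-th powers, which has index $r^s$. Put $\psi=1_\Phi-r^{-s}$, and write $\psi(D)=\sum_\chi\psi(\chi)\kappa_D(\chi)$ for a module $D$. Then $\psi(\cA)=0$. A proper subgroup $\Lambda$ of $\widehat\Gamma$ has a proper image in $\widehat\Gamma/\Phi$, so $|\Lambda\cap\Phi|\ge r^{1-s}|\Lambda|$. The characters of a quotient of $\Gamma$ form a subgroup of $\widehat\Gamma$, and hence
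\begin{equation}\label{eq:psi}
\psi(\F_q[\Gamma/\Gamma'])\ge r^{-s}|\Gamma/\Gamma'|\qquad\text{for every nontrivial subgroup }\Gamma'.
\end{equation}

Set $\eta_0=c_0/(2\log n)$ and $\eta=r^{-s}\eta_0/4$. Choose a module $U$ of dimension $k$ with $\kappa_U(\chi)=k/g-\eta_0\ell\psi(\chi)+O(1)$. To do so, round these targets down orbit by orbit, in order of decreasing orbit size, and carry the remainder forward. Consecutive orbit sizes differ by a factor of at most $r$, and the last orbit has size one. So each error is $O(1)$ and the total is exact. Since $k=Rn+O(\log n)$,
\begin{equation}\label{eq:multU}
\kappa_U(\chi)=R\ell-\eta_0\ell\psi(\chi)+O(\ell/\log^2n).
\end{equation}
Decompose $U=U_1\oplus U_2\oplus V$, where $\dim V=j$, the action on $V$ is trivial, and all multiplicities of $U_1$ and $U_2$ are at least $R\ell/3$. Put $U_0=U_1\oplus U_2$.

\textbf{The code.} Let $G:U\to M$ be a uniformly random homomorphism. Call $\bu\in U$ \emph{large} if the type of its $U_2$-component has dimension greater than $g/2$. For $\bv\in V$ and $\bx\in\cF$, define
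\[
N_\bv(\bx)=\frac1g\bigl|\{\bu\in U_0\text{ large}:(\bu+\bv)G+\bx\in B\}\bigr|,\qquad
\overline N(\bx)=\frac{|U_0|}g\Pr_{\bc\in M}[\bc+\bx\in B].
\]
An element fixed by a nontrivial element of $\Gamma$ has a type of dimension at most $g/r$. So $\Gamma$ acts freely on the large messages. It also fixes $\bv$ and $\bx$, and therefore $N_\bv(\bx)$ is an integer.

\begin{lemma}\label{lem:omega}
Let $\omega(\by)=z^{\wt(\by)}\bar z^{-|Y|}$ for $\by\in\F_q^Y$. For every $\by$,
\[
\E_{\bc\in M_Y}\,\omega(\bc+\by)\le2,\qquad
\E_{\bc\in M_Y}\Bigl(\E_{\bx\in\cF}\sqrt{\omega(\bc+\by+\bx)}\Bigr)^2\le2(3/4)^h .
\]
\end{lemma}

\begin{proof}
We have $\omega(\by)=\prod_{\iota\in Y}q\beta_\delta(y_\iota)$, so the first expectation factors over the packets. Each factor is $q$ times the probability that $Q$ independent samples from $\beta_\delta$ have a prescribed sum. This is at most $1+(q-1)(1-\tau)^Q\le1+n^{-2}$.

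For the second bound, expand the square using independent $\bx,\bx'\in\cF$. A packet on which $\bx=\bx'$ contributes the same factor as before. A packet on which they differ by $a\ne0$ contributes at most $q\bigl(\sum_y\sqrt{\beta_\delta(y)\beta_\delta(y+a)}\bigr)^Q\le1/2$. Finally, $\bx$ and $\bx'$ differ on each short orbit independently with probability at least $1/2$.
\end{proof}

Conditioning on the $Y$-part and using Lemma~\ref{lem:ball}(a), we obtain a constant $C_1$ with
\begin{equation}\label{eq:px}
\Pr_{\bc\in M}[\bc+\bx\in B]=O(n^{-1/2}q^{-Rn})\,\E_{\bc\in M_Y}\omega(\bc+\bx)\le C_1p .
\end{equation}
We set $\mu=C_1q^kp/g$. Then $\overline N\le\mu q^{-j}=o(1)$.

\subsection{Counting tuples of low-weight vectors}

From now on $1\le t\le\ell/\log^2n$. A \emph{monomial module} $E\subseteq\cA^t$ is specified by disjoint nonempty \emph{classes} $T\subseteq[t]$ and elements $\pi_i\in\F_q^*\cdot\Gamma$. It consists of the vectors whose $i$-th entry is $\pi_ia_T$ when $i\in T$, and zero when $i$ is in no class, where the $a_T\in\cA$ are arbitrary. There are $n^{O(t)}$ monomial modules. For each submodule $D$, fix a nearest one, $E(D)$.

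The \emph{profile} of a tuple in $U^t$ is the pair $(D,D_2)$ formed by its type and the type of its $U_2$-component. The \emph{defect} of the profile is $\dist(E(D),D)+\dim(D/D_2)$. By Lemma~\ref{lem:types}(c), at most $n^{O(t)}(8gq^t)^e$ profiles have defect $e$. Since $8gq^t\le q^{\eta\ell/4}$, for every $e_0\ge0$ we have
\begin{equation}\label{eq:sum}
\sum_{\text{profiles of defect }e\ge e_0}q^{-\eta\ell e}\le n^{O(t)}q^{-\eta\ell e_0/2}.
\end{equation}

\begin{lemma}\label{lem:regular}
Fix a profile $(D,D_2)$ of defect $e$ and numbers $0\le w_i\le|Y|$. Consider the tuples $(\bu_i)$ with this profile such that the regular part of $\bu_iG$ has weight at most $\delta n-w_i$ for all $i$. Their expected number is at most
\[
n^{O(t)}q^{-2\eta\ell e}\prod_T\min_{i\in T}z^{w_i}\bar z^{-|Y|},
\]
where $T$ runs over the classes of $E=E(D)$.
\end{lemma}

\begin{proof}
Put $\delta_i=(\delta n-w_i)/(\ell g)=\delta+O(1/\log^2n)$, and define $\Pi$ as in Section~\ref{sec:stab}. By Lemma~\ref{lem:types}(a),(b), it suffices to prove the stated bound for $|D[U]|\,\Pi$ with $e=\dist(D,E)$.

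Reorder the indices so that the first index of each class has the largest $w_i$ in its class. Let $P$ be the set of these first indices. Then $k_i(E)=g$ for $i\in P$ and $k_i(E)=0$ otherwise, and all multiplicities of $E$ equal $|P|$. Comparing $D$ with $E$ and using~\eqref{eq:multU}, we get
\begin{align*}
\dim D[U]&=|P|k+R\ell(\dim D-|P|g)-\eta_0\ell\psi(D)+O(e\ell/\log^2n),\\
\sum_ik_i(D)R(\delta_i)&=g\sum_{i\in P}R(\delta_i)+R\cdot(\dim D-|P|g)+O(e/\log^2n).
\end{align*}
Theorem~\ref{thm:stab} now gives
\begin{equation}\label{eq:exponent}
\log_q(|D[U]|\,\Pi)\le\sum_{i\in P}\bigl(k-\ell gR(\delta_i)\bigr)-\eta_0\ell\bigl(\psi(D)+2\partial(D)\bigr)+O(e\ell/\log^2n).
\end{equation}

Let $D^*$ be a repetition module nearest to $D$, and split its lines into $\Gamma$-orbits. A line with trivial stabilizer has $g$ disjoint translates, so its support meets each block at most once. Hence the free orbits span a monomial module. A nontrivial stabilizer $\Gamma'$ acts trivially on its line, because $r\nmid q-1$. The orbit of such a line spans a copy of $\F_q[\Gamma/\Gamma']$. Let $e'$ be the number of lines with nontrivial stabilizer. Then $e\le\partial(D)+e'$, and $\psi(D^*)\ge r^{-s}e'$ by~\eqref{eq:psi}. Since $|\psi|\le1$,
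\[
\psi(D)+2\partial(D)\ge\psi(D^*)+\partial(D)\ge r^{-s}e.
\]
As $\eta=\Theta(1/\log n)$, the last two terms of~\eqref{eq:exponent} sum to at most $-2\eta\ell e$. Finally,~\eqref{eq:tangent} gives $q^{k-\ell gR(\delta_i)}\le q^{k-Rn}z^{w_i}\bar z^{-|Y|}$, and $q^{k-Rn}=n^{O(1)}$.
\end{proof}

\begin{lemma}\label{lem:tuples}
Fix a profile $(D,D_2)$ of defect $e$. For any $\bx_1,\ldots,\bx_t\in\cF$, the expected number of tuples with this profile such that $\bu_iG+\bx_i\in B$ for all $i$ is at most $n^{O(t)}q^{-\eta\ell e}$. If $E(D)$ has a class with at least two elements, then the average of this expectation over uniform, pairwise independent $\bx_1,\ldots,\bx_t$ is at most $n^{O(t)}q^{-\eta\ell e}(3/4)^h$.
\end{lemma}

\begin{proof}
For each tuple with this profile, the $Y$-parts $(\bc_i)$ of its image are uniform in $D[M_Y]$ and independent of the regular parts. By Lemma~\ref{lem:regular}, the expected number is at most
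\[
n^{O(t)}q^{-2\eta\ell e}\;\E\prod_T\min_{i\in T}\omega(\bc_i+\bx_i).
\]
Let $E=E(D)$. By~\eqref{eq:multY}, the index of $D[M_Y]$ in $(D+E)[M_Y]$ is at most $q^{\eta\ell e}$. At the cost of this factor, we may take $(\bc_i)$ uniform in the larger space. Condition on its coset $(\by_i)+E[M_Y]$. The expectation then splits into a product over the classes, with factors
\[
\E_{\bc\in M_Y}\min_{i\in T}\omega(\pi_i\bc+\by_i+\bx_i).
\]
Each $\pi_i$ permutes $M_Y$, so each factor is at most $2$ by Lemma~\ref{lem:omega}. If $T$ contains distinct $i$ and $i'$, bound the minimum by the geometric mean of these two terms, and average over the independent vectors $\bx_i,\bx_{i'}$. The Cauchy-Schwarz inequality in $\bc$ and Lemma~\ref{lem:omega} bound the result by $2(3/4)^h$.
\end{proof}

\subsection{Uniformity of the cosets}

Fix $\nu>0$ small enough that $2\nu<1-1/q$ and $H_q(2\nu)<R/4$.

\begin{lemma}\label{lem:good}
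With probability $1-o(1)$, both of the following hold.
\begin{enumerate}
\item[(a)] If $\bu\in U$ is nonzero and not large, then the regular part of $\bu G$ has weight at least $d$.
\item[(b)] If $\by\in M$ is nonzero and orthogonal to $U_1G$, then its regular part has distance at least $\nu\ell g$ from both the zero vector and the all-one vector.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Lemma~\ref{lem:regular} with $t=1$ and $w_1=0$. If $E(D)=0$, then $e\ge1$ and the product is empty. If $E(D)=\cA$, then $e\ge g/2$ and the product is $\bar z^{-|Y|}\le q^{\eta\ell e}$. In both cases the expected number of violations with the given profile is at most $n^{O(1)}q^{-\eta\ell e}$. Now use~\eqref{eq:sum} with $e_0=1$.

For (b), note that the dot product is nondegenerate on $M$, since $Q$ is coprime to $q$. Let $\by\in M$ have type $D\ne0$. The homomorphism $M\to\cA$ given by $\bc\mapsto\sum_\gamma(\gamma\by\cdot\bc)\gamma$ then has rank $\dim\cA\by=\dim D$. If $\by$ is orthogonal to $U_1G$, this homomorphism vanishes on $U_1G$. That has probability at most $q^{-(R\ell/3)\dim D}$.

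Two regular parts in one ball of radius $\nu\ell g$ differ by a vector of weight at most $2\nu\ell g$. By Lemma~\ref{lem:entropy} and~\eqref{eq:multY}, at most $2q^{(H_q(2\nu)+o(1))\ell\dim D}$ vectors of type $D$ have their regular part in one of the two forbidden balls. There are at most $g^i$ ideals of dimension $i$, so a union bound completes the proof.
\end{proof}

Let $\cE$ be the event in part (b). It depends only on the restriction $G_1$ of $G$ to $U_1$.

\begin{lemma}\label{lem:moments}
Let $\bv\in V$, and let $\bx_1,\ldots,\bx_t\in\cF$ be uniform, pairwise independent, and independent of $G$. Then
\[
\E\Bigl[1_\cE\,\Bigl|\E\Bigl[\prod_iN_\bv(\bx_i)\Bigm|G_1,\bx_1,\ldots,\bx_t\Bigr]-\prod_i\overline N(\bx_i)\Bigr|\Bigr]\le\exp(-h/\log^2n).
\]
\end{lemma}

\begin{proof}
Expand the product as a sum over tuples of large messages $\bu_i\in U_0$. Let $(D,D_2)$ be the profile of $(\bu_i+\bv)_i$, and put $e_0=h/\ell<g/2$. We split the sum in two.

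\medskip\noindent\textbf{Case 1: $D_2$ has codimension less than $e_0$ in $\cA^t$.}
Any tuple in $U_0^t$ with this property consists of large messages. By Lemma~\ref{lem:types}(c) and the formula for $\dim D_2[U_2]$, all but a fraction $q^{-Rh/4}$ of $U_0^t$ has this property.

Fix $G_1\in\cE$, the vector $\bv G$, and the $U_2$-components of the $\bu_i$. Average over their $U_1$-components and over the restriction of $G$ to $U_2$. The tuple $((\bu_i+\bv)G)_i$ is then uniform on a coset in $M^t$ of $L=(U_1G)^t+D_2[M]$. The codimension of $L$ in $M^t$ is at most $2\ell e_0=2h$. By Fourier expansion, the probability that $(\bu_i+\bv)G+\bx_i\in B$ for all $i$ is a sum over the tuples $(\by_i)\in M^t$ orthogonal to $L$. The summand is a phase times
\[
\prod_i\E_{\bc\in M}\bigl[1_B(\bc+\bx_i)\,\mathsf e(\by_i\cdot\bc)\bigr].
\]
The zero tuple contributes $\prod_i\Pr_{\bc\in M}[\bc+\bx_i\in B]$. In any other term, each factor has modulus at most $C_1p$ by~\eqref{eq:px}, and some $\by_i$ is nonzero and orthogonal to $U_1G$. Conditioning on the $Y$-part and using $\cE$, Lemma~\ref{lem:ball}(b) and Lemma~\ref{lem:omega}, that factor has modulus at most $\exp(-\Omega(n))p$. Since $C_1p|U_0|/g\le1$, the total contribution of Case~1 is
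\[
\prod_i\overline N(\bx_i)+O\bigl(q^{-Rh/4}+q^{2h}\exp(-\Omega(n))\bigr).
\]

\medskip\noindent\textbf{Case 2: $D_2$ has codimension at least $e_0$.}
This contribution is nonnegative, so we may drop $1_\cE$ and take its full expectation. By Lemma~\ref{lem:tuples} and~\eqref{eq:sum}, the profiles of defect at least $e_0$ contribute at most $n^{O(t)}q^{-\eta h/2}$.

For any other profile, $\dist(D_2,E(D))<e_0$, so $E(D)\ne\cA^t$. The projection of $D_2$ to each block has dimension greater than $g/2$, because the messages are large. Hence every index lies in a class of $E(D)$, and some class has at least two elements. By Lemma~\ref{lem:tuples} and~\eqref{eq:sum}, these profiles contribute at most $n^{O(t)}(3/4)^h$.

Since $t\log n\le\ell$, $h/\ell\ge n^{\Omega(1)}$ and $h=o(n)$, all the errors are $\exp(-\Omega(h/\log n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Let $t=2^\sigma$. Expand $\|N_\bv-\overline N\|_{U^\sigma}^t$ into $2^t$ signed products. If every $N_\bv$ is replaced by $\overline N$, the products cancel. Applying Lemma~\ref{lem:moments} to each nonempty subset of the $t$ arguments, and using $\overline N\le1$, gives
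\[
\E\bigl[1_\cE\|N_\bv-\overline N\|_{U^\sigma}^t\bigr]\le2^t\exp(-h/\log^2n).
\]
Since $t+j=o(h/\log^2n)$, Markov's inequality and a union bound over $V$ show that (iii) holds with probability $1-o(1)$.

Next consider $\E N_{\mathbf0}(\mathbf0)$. The messages of type $\cA$ contribute at most $\overline N(\mathbf0)=o(1)$. Every other large message has defect at least one, so these contribute $o(1)$ by Lemma~\ref{lem:tuples} and~\eqref{eq:sum}. Thus $N_{\mathbf0}(\mathbf0)=0$ with probability $1-o(1)$.

Fix $G$ for which this equality, (iii) and Lemma~\ref{lem:good}(a) all hold. For large messages, (i) and (ii) follow from the definition of $N_\bv$. For the other messages they follow from Lemma~\ref{lem:good}(a), because vectors in $\cF$ have zero regular part.
\end{proof}

\section{Improvement of the Gilbert-Varshamov Bound for Linear Codes}\label{sec:linear}

\begin{thm}\label{thm:linear}
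Let $q$ be a prime power, $0<\delta<1-1/q$, $\eps>0$ and $d-1=\lfloor\delta n\rfloor$. Put $\theta_q=\frac{\log_2q}{3(q-1)}$. For all sufficiently large $n$, there is a $q$-ary linear code of length $n$, dimension $k$ and minimum distance at least $d$ whenever
\[
q^k\le n^{1+\theta_q-\eps}\,\frac{q^n}{\Vol_q(n,d-1)}.
\]
\end{thm}

We will add to $G$ a linear map from $V$ to $\cF$. The next lemma finds this map. Call a nonzero vector \emph{normalized} if its first nonzero entry is $1$.

\begin{lemma}\label{lem:sieve}
There is $c_2=c_2(q)>0$ such that the following holds for all large $b$. Let $a\ge1$ satisfy $q^a\le b$, and put $V=\F_q^{a+b}$, $\sigma=(q-1)a+2$ and $\mu_0=c_2bq^{-b}$. Let $\cF$ be a finite $\F_q$-space. Suppose that $\overline N:\cF\to[0,\mu_0]$ and $N_\bv:\cF\to\Z_{\ge0}$ satisfy
\[
\|N_\bv-\overline N\|_{U^\sigma}\le\eps_1:=q^{-3b^2}\qquad\text{for all }\bv\in V.
\]
Then there is a linear map $\phi:V\to\cF$ with $N_\bv(\phi(\bv))=0$ for every normalized $\bv$.
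\end{lemma}

\begin{proof}
Choose $\phi$ uniformly. Write $X_\bv=N_\bv(\phi(\bv))$ and $f_\bv=X_\bv-\overline N(\phi(\bv))$, and call $\bv$ \emph{bad} if $X_\bv>0$. Order the normalized vectors lexicographically, with $0$ as the least element of $\F_q$. Put two of them in the same \emph{cell} if they have the same leading position and the same first $a$ entries. The cells are intervals in this order. There are at most $2b$ cells, each of size at most $q^b$.

Let $P_\bv$ be the probability that no vector before $\bv$ is bad. We prove by induction that
\begin{equation}\label{eq:first}
\Pr[\bv\text{ is the first bad vector}]\le2\mu_0P_\bv ,
\end{equation}
which implies the lemma. Let $F$ be the cell of $\bv$, and let $\mathcal H$ be the event that no earlier cell contains a bad vector. The induction hypothesis gives $\Pr[\mathcal H]\ge\exp(-6c_2b^2)$ and, for small $c_2$,
\begin{equation}\label{eq:lower}
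P_\bv\ge\exp(-3c_2b)\Pr[\mathcal H],\qquad \mu_0P_\bv\ge q^{-b^2}.
\end{equation}

\medskip\noindent\textbf{Step 1: separating $F$ from the earlier cells.}
Let $i$ be the leading position of $\bv$. A vector $\bw$ in an earlier cell satisfies $w_i=0$, or $w_l=\lambda w_i$ for some $i<l\le a$ and $\lambda\ne v_l$. So the earlier cells are covered by at most $(q-1)a$ hyperplanes, all disjoint from $F$.

Let $\bw\in F$. Let $\Psi$ be a product of two functions of $\phi$ with values in $[-1,1]$, each depending only on the restriction of $\phi$ to a hyperplane that avoids $\bw$. Then $1_{\mathcal H}\Psi$ is a product of $\sigma$ such functions, some possibly constant. Write the hyperplanes as $\ker\xi_l$ with $\xi_l(\bw)=1$. Replace $\phi$ by $\phi+\sum_l\xi_l(\cdot)\by_l$ with independent uniform $\by_l\in\cF$, which does not change its distribution. The $l$-th function does not depend on $\by_l$, so Lemma~\ref{lem:box} gives
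\begin{equation}\label{eq:mix}
|\E[f_\bw1_{\mathcal H}\Psi]|\le\eps_1 .
\end{equation}
In particular,
\begin{equation}\label{eq:peel}
\E[X_\bw1_{\mathcal H}\Psi]\le\mu_0\,\E[1_{\mathcal H}\Psi]+\eps_1\qquad\text{if }\Psi\ge0 .
\end{equation}

\medskip\noindent\textbf{Step 2: sieving inside $F$.}
Let $Z$ be the set of bad vectors of $F$ that precede $\bv$, and let $\rho=\lfloor b/2\rfloor$. Call $Z$ \emph{tame} if $|Z|\le\rho$ and $Z\cup\{\bv\}$ is linearly independent. With $\xi$ a uniform linear form subject to $\xi(\bv)=1$, define
\[
\Theta=\E_\xi\bigl[(1-q)^{|Z\cap\ker\xi|}\,1_{|Z\cap\ker\xi|\le\rho}\bigr].
\]
Always $|\Theta|\le q^\rho$. If $Z$ is tame, the values of $\xi$ on $Z$ are independent and uniform, so $\Theta=1_{Z=\emptyset}$. Applying~\eqref{eq:mix} for each $\xi$ gives $|\E[f_\bv1_{\mathcal H}\Theta]|\le q^\rho\eps_1$. Hence the left side of~\eqref{eq:first} is at most
\begin{equation}\label{eq:split}
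\E[X_\bv1_{\mathcal H}1_{Z=\emptyset}]\le\mu_0P_\bv+q^\rho\eps_1+2q^\rho\,\E\bigl[(X_\bv+\mu_0)1_{\mathcal H}1_{Z\text{ not tame}}\bigr].
\end{equation}

\medskip\noindent\textbf{Step 3: the error term.}
Suppose that $Z$ is not tame. Then it contains a set $S$ such that $S\cup\{\bv\}$ is independent and one of the following holds: $|S|=\rho$; or $|S|<\rho$ and $Z$ contains a further vector $\bw\in\spn(S\cup\{\bv\})$. There are at most $q^{b^2}$ possible witnesses $S$ or $(S,\bw)$.

Fix a witness with $i$ vectors. Apply~\eqref{eq:peel} to $\bv$, then to the elements of $S$, and last to $\bw$ if it is present. This is allowed: at each stage the remaining elements of $S$ lie in one hyperplane avoiding the current vector, and $\bw$, if it remains, lies in another. Here we use that distinct normalized vectors are not proportional. We obtain
\[
\E\bigl[(X_\bv+\mu_0)1_{\mathcal H}1_{\text{all vectors of the witness are bad}}\bigr]\le2\mu_0^{i+1}\Pr[\mathcal H]+O(\eps_1).
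\]
There are at most $q^{bl}/l!$ sets $S$ of size $l$, and for each at most $q^{l+1}$ choices of $\bw$. So the last term of~\eqref{eq:split} is at most
\[
4\mu_0\Pr[\mathcal H]\Bigl(\frac{(qc_2b)^\rho}{\rho!}+q^{\rho+1}\mu_0\exp(qc_2b)\Bigr)+O\bigl(q^{\rho+b^2}\eps_1\bigr).
\]
If $c_2$ is small enough, the expression in large parentheses is at most $q^{-b/3}=o(\exp(-3c_2b))$. By~\eqref{eq:lower}, the right side of~\eqref{eq:split} is $(1+o(1))\mu_0P_\bv$. This proves~\eqref{eq:first}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Note that $\theta_q\le1/3$. We may assume that $\eps<\theta_q$ and, by passing to subcodes, that $k$ is the largest integer with $q^kp\le n^{1+\theta_q-\eps}$. Take $\alpha=1/3-\eps/2$, choose $s$ with $1-1/s>3\alpha$, and let $\ell,h$ be given by Theorem~\ref{thm:code}. Let $a$ be the largest integer for which $\sigma=(q-1)a+2$ satisfies $2^\sigma\le\ell/\log^2n$. Put $b=\lfloor R\ell/20\rfloor$ and $j=a+b$. Then
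\[
q^a=\Theta\bigl((\ell/\log^2n)^{3\theta_q}\bigr),\qquad\text{so}\qquad n^{\theta_q-\eps/2-o(1)}\le q^a\le b.
\]

Apply Theorem~\ref{thm:code}. We have $\mu=O(n^{\alpha+\theta_q-\eps})=o(bq^a)$, so $\overline N\le c_2bq^{-b}$. Since $h/\ell^3\to\infty$, the bound in (iii) is at most $\exp(-h/(2\ell))\le q^{-3b^2}$. Lemma~\ref{lem:sieve} therefore supplies a linear map $\phi:V\to\cF$. Consider the linear encoding
\[
\bu+\bv\longmapsto(\bu+\bv)G+\phi(\bv)\qquad(\bu\in U_0,\ \bv\in V).
\]
A nonzero message with $\bv=\mathbf0$ is encoded with weight at least $d$ by (i). If $\bv\ne\mathbf0$, scale the message so that $\bv$ is normalized and apply (ii). Hence the image has dimension $k$ and minimum distance at least $d$.
\end{proof}

\begin{rmk}\label{rmk:limit}
For $q=2$, the gain over $n$ is about $t=2^\sigma$. The moment estimate requires $t\le\ell$. The sieve requires precision $\exp(-\Omega(t\ell))$, whereas the Gowers norm provides about $\exp(-h/t)$ with $h\le n$. These constraints force $t\le n^{1/3}$, so reaching the factor $n^{2-\eps}$ with linear codes would need a different sieve.
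\end{rmk}

\section{Improvement of the Gilbert-Varshamov Bound for Non-Linear Codes}\label{sec:general}

\begin{thm}\label{thm:general}
Let $q$ be a prime power, $0<\delta<1-1/q$, $\eps>0$ and $d-1=\lfloor\delta n\rfloor$. For all sufficiently large $n$,
\[
A_q(n,d)\ge n^{2-\eps}\,\frac{q^n}{\Vol_q(n,d-1)}.
\]
The code can be taken to be a union of $O(n^2)$ cosets of a linear code.
\end{thm}

The map $\phi$ no longer has to be linear, so we can choose its values one at a time. The next lemma is a multipartite form of the greedy argument of Alon, Krivelevich and Sudakov~\cite{AKS} for independent sets in pseudorandom graphs.

\begin{lemma}\label{lem:greedy}
Let $V$ and $\cF$ be finite $\F_q$-spaces, and fix a total order on $V$. Let $0<\mu_0\le1/10$ and $\mu=|V|\mu_0$. Suppose that $\overline N:\cF\to[0,\mu_0]$ and $N_\bv:\cF\to\Z_{\ge0}$ satisfy
\[
\|N_\bv-\overline N\|_{U^2}\le\eps_1:=\mu_0\exp(-6\mu)/|V|\qquad\text{for all }\bv\in V.
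\]
Then there is a map $\phi:V\to\cF$ with $N_{\bw-\bv}(\phi(\bw)-\phi(\bv))=0$ whenever $\bv<\bw$.
\end{lemma}

\begin{proof}
Choose the values of $\phi$ in order. For each $\bw$ not yet treated, let $A_\bw\subseteq\cF$ be the set of values compatible with the choices made so far. We show that each step can be made to remove at most a fraction $2\mu_0$ of every $A_\bw$. All these sets then keep density at least $(1-2\mu_0)^{|V|}\ge\exp(-3\mu)$.

Suppose that $\bv$ is next. For $\bw>\bv$, put
\[
T_\bw(\bx)=\E_{\by\in\cF}\bigl[1_{A_\bw}(\by)\,(N_{\bw-\bv}-\overline N)(\by-\bx)\bigr].
\]
Lemma~\ref{lem:box} gives $\E_\bx|T_\bw(\bx)|\le\eps_1$. So some $\bx\in A_\bv$ satisfies
\[
\sum_{\bw>\bv}|T_\bw(\bx)|\le|V|\eps_1\exp(3\mu)=\mu_0\exp(-3\mu).
\]
Set $\phi(\bv)=\bx$. Since $N_{\bw-\bv}$ takes nonnegative integer values, the set removed from $A_\bw$ has density at most $\mu_0|A_\bw|/|\cF|+|T_\bw(\bx)|\le2\mu_0|A_\bw|/|\cF|$.
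\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $\eps<1$. Apply Theorem~\ref{thm:code} with $\alpha=\eps/3$, $s=\lceil3/\eps\rceil$, $\sigma=2$ and $j=\lceil2\log_qn\rceil$, and with $k$ the least integer such that $q^kp\ge n^{2-\eps}$. Then $\mu=O(n^{1-2\eps/3})$, and we may assume that $\mu\ge1$. Since $h\ge n^{1-\eps/3}$, the bound in (iii) is at most $\exp(-n^{1-\eps/2})$. So Lemma~\ref{lem:greedy} applies with $\mu_0=\mu q^{-j}$. With the resulting map $\phi$, put
\[
\cC=\{(\bu+\bv)G+\phi(\bv):\bu\in U_0,\ \bv\in V\}.
\]
Two distinct messages with the same $\bv$ give words at distance at least $d$ by (i). If their $V$-components are $\bv<\bw$, the difference of the two words has the form $(\bu+\bw-\bv)G+\phi(\bw)-\phi(\bv)$ with $\bu\in U_0$. This has weight at least $d$ by (ii). Thus $\cC$ has minimum distance at least $d$ and size $q^k\ge n^{2-\eps}/p$, and it is a union of $q^j=O(n^2)$ cosets of $U_0G$.
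\end{proof}

\end{document}
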